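\documentclass[11pt]{amsart}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amssymb}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\aut}{\mathfrak{aut}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hilb}{Hilb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\title{Convergence of the Sasaki-Ricci Flow and the Hamilton-Tian Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

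\begin{document}
\begin{abstract}
We prove the Hamilton-Tian conjecture for the Sasaki-Ricci flow, in every dimension and for every Reeb field. With no curvature or stability hypothesis, the flow on a transversely Fano Sasaki manifold converges to a Sasaki-Ricci soliton on the link of a log terminal affine cone, smoothly away from a set of codimension four. The limit is unique and does not depend on the initial metric. We then show that the manifold itself carries a soliton if and only if the lowest positive eigenvalue of the $\dbar$ Laplacian on transverse foliate vector fields does not tend to zero. In particular, the flow converges exponentially fast whenever a Sasaki-Einstein metric exists.
\end{abstract}
\maketitle

\section{Introduction}

The Sasaki-Ricci flow was introduced by Smoczyk, Wang and Zhang \cite{SWZ} as a means of finding Sasaki-Einstein metrics. When the basic first Chern class is positive such metrics need not exist, and they conjectured that the flow converges in a suitable sense to a Sasaki-Ricci soliton. This is the Sasaki form of the Hamilton-Tian conjecture. For Fano manifolds that conjecture was proved by Tian and Zhang \cite{TZ} in complex dimension at most three, and by Chen and Wang \cite{CW} and Bamler \cite{Bam} in general; see also Wang and Zhu \cite{WZ1}. The limit is unique \cite{CSW} and independent of the initial metric \cite{HanLi,WZ2}. These theorems cover regular Sasaki manifolds. In general the leaf space of the Reeb foliation is an orbifold, or is not even Hausdorff.

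For general Sasaki manifolds, Collins \cite{Col} extended the work of \cite{PS,PSSW,Zh} and proved convergence under stability conditions. Let $\E$ be the sheaf of transverse foliate vector fields, and let $\lambda_t$ be the lowest positive eigenvalue of the $\dbar$ Laplacian on sections of $\E^{1,0}$ at time $t$. His conditions are as follows.
\begin{enumerate}
\item[(M)] The Mabuchi energy has a lower bound.
\item[(F)] The Futaki invariant is zero.
\item[(C)] No $C^\infty$ limit of pull-backs of the Sasaki structure has larger $\dim H^0(\E^{1,0})$.
\item[(T)] $\inf_t\lambda_t>0$.
\end{enumerate}
He showed that the flow converges exponentially to a Sasaki-Einstein metric if (M) and (C) hold and the transverse curvature stays bounded, and also if (F) and (T) hold. Collins and Jacob \cite{CJ} proved convergence when a Sasaki-Einstein metric exists and there are no continuous transverse automorphisms. The conjecture itself has been treated in low dimensions: on $S^3$ by Wang and Zhang \cite{WaZh}, and, under restrictions on the singularities of the foliation, by Chang, Chang, Han, Lin and Wu \cite{CCHLW} for quasi-regular structures up to dimension seven and by Chang, Han, Lin and Wu \cite{CHLW} in dimension five. The last two papers follow the method of \cite{TZ}, which uses an $L^4$ bound for the Ricci curvature and so limits the dimension.

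We remove all of these hypotheses. Throughout, $(S,\xi,\eta,\Phi,g_0)$ is a compact connected Sasaki manifold of dimension $2n+1\geq3$ whose transverse Ricci form lies in the basic class of $(n+1)d\eta$. We call such a manifold \emph{transversely Fano}. We write $X$ for its cone with the vertex added, and $g(t)$ for the normalized Sasaki-Ricci flow starting at $g_0$.

\begin{Theorem}\label{main}
Let $S$ be transversely Fano. As $t\to\infty$, $(S,g(t))$ converges in the Gromov-Hausdorff sense to a compact space $S_\infty$ with the following properties.
\begin{enumerate}
\item[{\it(i)}] The cone over $S_\infty$ is homeomorphic to a normal affine variety $W$ with log terminal singularities, which is an equivariant flat limit of $X$.
\item[{\it(ii)}] Let $\Sigma=S_\infty\cap W_{\rm sing}$. On $S_\infty\setminus\Sigma$ the Sasaki structures converge in the $C^\infty$ Cheeger-Gromov sense to a Sasaki-Ricci soliton, whose metric completion is $S_\infty$. The $s$-neighbourhood of $\Sigma$ has volume at most $Cs^4$.
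\item[{\it(iii)}] If (M) holds, then the soliton is Sasaki-Einstein.
\item[{\it(iv)}] Up to isomorphism, $W$ and the soliton do not depend on the choice of $g_0$ in its class.
\end{enumerate}
\end{Theorem}

Our second theorem decides when the limit lives on $S$ itself, and gives the meaning of (T) in the absence of (F). We write $\aut$ for the Lie algebra of holomorphic vector fields commuting with $\xi$.

\begin{Theorem}\label{main2}
For a transversely Fano $S$ the following are equivalent.
\begin{enumerate}
\item[{\it(a)}] $\limsup_{t\to\infty}\lambda_t>0$ for some initial metric in the class of $g_0$.
\item[{\it(b)}] Condition (T) holds for every initial metric in the class.
\item[{\it(c)}] $\dim\aut(W)\leq\dim\aut(X)$.
\item[{\it(d)}] $(W,\xi)$ is isomorphic to $(X,\xi)$.
\item[{\it(e)}] The class contains a Sasaki-Ricci soliton.
\item[{\it(f)}] From every initial metric in the class, the flow converges in $C^\infty$ to a Sasaki-Ricci soliton, modulo automorphisms of $(X,\xi)$.
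\end{enumerate}
\end{Theorem}

\begin{corollary}\label{cor}
The flow converges exponentially fast in $C^\infty$ to a Sasaki-Einstein metric if and only if the class contains such a metric, if and only if (F) holds and $\lambda_t\not\to0$.
\end{corollary}

By the theorem of Collins and Sz\'ekelyhidi \cite{CS}, the conditions in the corollary are also equivalent to the K-stability of $(X,\xi)$. The analytic basis of these results is the following non-collapsing and partial $C^0$ estimate.

\begin{Theorem}\label{partial}
There are $c,C,D_0>0$, independent of $t$, such that
\[
cs^{2n+1}\leq\Vol B_{g(t)}(x,s)\leq Cs^{2n+1}\qquad(x\in S,\ 0<s\leq1).
\]
Moreover, if $(f_j)$ is an $L^2(S,g(t))$-orthonormal basis of the span of the homogeneous holomorphic functions on $X$ with degrees in $(0,D_0]$, then $\sum|f_j|^2\geq c$ on $(S,g(t))$.
\end{Theorem}

The proof uses neither Cheeger-Colding theory nor the structure theory of Ricci flows. It rests on two observations about a single time slice. First, the Ricci tensor is a divergence of a bounded tensor up to bounded terms, and this makes Ni's entropy \cite{Ni} almost monotone. Second, at a scale where the entropy is almost constant, the heat kernel weight satisfies a Poincar\'e inequality for one-forms, and this produces peak functions on the cone.

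Much of the rest adapts known ideas. Integration by parts of the Ricci term in Moser's iteration is used in \cite{TZ}, and weighted estimates for one-forms appear in another context in \cite{LZ}. The passage from peak functions to a normal variety follows Donaldson and Sun \cite{DS1}. The idea of deducing the Hamilton-Tian conjecture from the partial $C^0$ estimate is due to Wang and Zhu \cite{WZ1}. The uniqueness argument follows the scheme of \cite{DS2,CSW}, applied to a path of initial metrics; compare \cite{WZ2}.

The paper is organized as follows. In \S2 we fix notation and collect facts about the flow. In \S3 we prove the entropy and heat kernel estimates, and in \S4 we prove Theorem~\ref{partial}. In \S5 and \S6 we prove Theorem~\ref{main} {\it(i)--(iii)} along subsequences. In \S7 we study vector fields on the limit. We finish the proof of Theorem~\ref{main} in \S8, and prove Theorem~\ref{main2} in \S9.

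\section{Sasaki Manifolds and the Sasaki-Ricci Flow}

Put $m=n+1$ and $N=2n+1$. The cone has metric $\bar g=dr^2+r^2g$, K\"ahler form $\omega=\frac12\ddb r^2$ and Reeb field $\xi=J(r\partial_r)$. The flow of $\xi$ is dense in a compact torus $\T$. With its vertex $o$, the cone $X$ is a normal affine variety with coordinate ring $\cR=\bigoplus_k\cR_k$, where $r\partial_rf=kf$ for $f\in\cR_k$; see \cite{CS}. The degrees $k$ form a discrete subset of $[0,\infty)$, and the $\cR_k$ are the weight spaces of $\T$. They are finite dimensional.

A \emph{potential} is a function $\psi=2m\log r$, where $r$ is the radial function of a K\"ahler cone metric on $X$ with Reeb field $\xi$. Potentials differ by basic functions and form a convex set. We identify each link $\{r=1\}$ with $S$ along rays, and the resulting metrics form the \emph{class} of $g_0$. The symbols $\square=\hat g^{j\bar k}\partial_j\partial_{\bar k}$, $|\partial f|$, $\nabla\nabla f$ and $\bar\nabla\bar\nabla f$ refer to the transverse K\"ahler form $\hat\omega=\ddb\psi=m\,d\eta$. The symbols $\Delta$, $|\nabla f|$, $\nabla^2f$ and $dv$ are Riemannian.

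Let $d\mu=dv/\Vol(S)$. The Ricci potential $u$ is defined by $\hat\omega-Ric^T=\ddb u$ and the condition that $d\nu=e^{-u}d\mu$ is a probability measure. Put $a=\int u\,d\nu\leq0$. The metric is a \emph{Sasaki-Ricci soliton} if $\nabla\nabla u=0$, and is Sasaki-Einstein if $u=0$.

On the cone $Ric(\omega)=-\ddb u$, so the volume form $\Theta=e^{-u}\omega^m/m!$ has zero Ricci form. Up to a constant factor it is independent of $\psi$. The transverse Calabi-Yau theorem \cite{ElK}, followed by a $\mathcal D$-homothety, gives a metric of positive Ricci curvature on $S$. Hence $\pi_1(S)$ is finite, and $\Theta=|\Omega|^{2/l}$ for a nowhere vanishing holomorphic $l$-canonical form $\Omega$ on $X\setminus o$. We fix $\Theta$, and call a potential \emph{normalized} if it gives this volume form. For normalized potentials
\begin{equation}\label{MA}
u'-u=\log(\hat\omega'^n/\hat\omega^n)+\psi'-\psi,\qquad d\nu'=e^{-(\psi'-\psi)}d\nu .
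\end{equation}
They form a level set of the functional $\mathcal D(\psi)=-\log\int_{\psi\leq0}\Theta$, whose variation is $\int\dot\psi\,d\nu$.

After a constant rescaling of time, the Sasaki-Ricci flow is $\partial_t\hat\omega=\hat\omega-Ric^T$, or
\begin{equation}\label{flow}
\dot\psi=u-a .
\end{equation}
It exists for all time \cite{SWZ} and preserves the normalization, and $\dot u=\square u+u-a$. We fix two normalized initial potentials and a smooth path of normalized potentials between them, with parameter $\sigma\in[0,1]$, and we consider all of these flows at once. \emph{Constants are independent of $\sigma$ and $t$.}

The operator $L=-\square+\hat g^{j\bar k}u_j\partial_{\bar k}$ on basic functions is $\dbar^*\dbar$ for the measure $\nu$. Commuting derivatives gives
\begin{equation}\label{Lid}
\nabla_{\bar k}(Lf-f)=-e^{u}\hat g^{j\bar l}\nabla_j(e^{-u}\nabla_{\bar l}\nabla_{\bar k}f).
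\end{equation}
So its positive eigenvalues are at least one, and the Hermitian form
\[
Q(f)=\int|\dbar f|^2d\nu-\int\Big|f-\int f\,d\nu\Big|^2d\nu
\]
is non-negative. Along the flow $\dot a=Q(u)\geq0$.

We also recall a local fact. In holomorphic coordinates with $\psi=z^0+\bar z^0+h(z^1,\dots,z^n)$, a $(1,0)$ field $V$ with basic coefficients has $V\psi=V^0+V^jh_j$. It follows that $V\mapsto\theta=V\psi$ is a bijection from the holomorphic fields commuting with $\xi$ to the basic functions with $\bar\nabla\bar\nabla\theta=0$. The transverse part of $V$ is $\hat g^{j\bar k}\theta_{\bar k}$. Since $H^{0,1}_B(S)=0$, we get $\dim H^0(\E^{1,0})=\dim\aut(X)-1$.

Perelman's estimates were extended to this flow by Collins \cite{Col1} and He \cite{He}.

\begin{Theorem}[\cite{Col1,He}]\label{Per}
Along the flow $|u|+|\nabla u|+|\square u|\leq C$, and every basic $f$ with $\int f^2dv=1$ satisfies
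\begin{equation}\label{basicLS}
\int f^2\log f^2\,dv\leq\int(4|\nabla f|^2+R^Tf^2)\,dv+C .
\end{equation}
\end{Theorem}

Let us explain why the constants are uniform in $\sigma$. Monotonicity of the transverse entropy gives \eqref{basicLS}. It also gives the volume bound $cs^{2n}$ for a tube of small radius $s$ about a Reeb orbit on which $|R^T|\leq s^{-2}$. These constants depend on a lower bound for the initial entropy at bounded scales. The maximum principle gives $u+C_0\geq1$ and $|\nabla u|^2+|\square u|\leq C(u+C_0)$, with constants depending on $\|u(0)\|_{C^2}$. All these data are uniform in $\sigma$, and they bound $u$ as follows. If $h=\log(u+C_0)$ takes a large value $k$, then $\Vol\{|h-k|\leq1\}\geq e^{-Ck}$. Take $f$ proportional to $e^{-K|h-k|}$, with $K$ fixed and large. Integrating $R^T={\rm const}-\Delta u$ by parts in \eqref{basicLS} gives $\int f^2\log f^2\leq C$, while half the mass of $f^2$ lies in $\{|h-k|\leq k/2\}$. So this set has volume at least $c$, which is possible for only boundedly many $k=4^j$.

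For Fano manifolds the next result is due to Dervan and Sz\'ekelyhidi \cite{DSz}. Our proof is in the spirit of Hisamoto \cite{His}.

\begin{prop}\label{astar}
Let $a_*$ be the supremum of $a$ over all potentials. Then $a(t)\to a_*$, uniformly in $\sigma$.
\end{prop}
\begin{proof}
We use two known facts. Two potentials are joined by a weak geodesic, which is $C^1$ and is a uniform limit of smooth paths with $\ddot\psi\geq|\partial\dot\psi|^2$ \cite{GZ}. If it is parametrized by $[0,1]$, the $L^1(\mu)$ norm of its initial velocity is the infimum of the lengths $\iint|\dot\psi|\,d\mu\,ds$ of paths with the same endpoints \cite{HeLi}. As $\ddot{\mathcal D}=\int(\ddot\psi-|\partial\dot\psi|^2)d\nu+Q(\dot\psi)$, the functional $\mathcal D$ is convex on weak geodesics.

Let $\psi'$ be normalized. Join it to $\psi(0)$ in unit time, and then follow the path $\psi(t)+\int_0^ta$, whose velocity is $u$, up to time $t$. Let $v$ be the initial velocity of the weak geodesic on $[0,t+1]$ with the same endpoints. Subtracting a linear function of time from both paths, we get for every $c\in\mathbb R$
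\[
(t+1)\int|v-c|\,d\mu'\leq\int_0^{t+1}\!\!\int|\dot\psi-c|\,d\mu\,ds ,
\]
where the right side refers to the broken path. Letting $c\to\pm\infty$ shows that equality holds with affine functions in place of $|\cdot-c|$. So the inequality holds for all convex functions. Since $\int e^{-u}d\mu=1$, we obtain $(t+1)\int e^{-v}d\mu'\leq t+C(\psi')$. By Jensen's inequality and the convexity of $\mathcal D$,
\[
a(\psi')\leq\int v\,d\nu'+\log\int e^{-v}d\mu'\leq\frac1{t+1}\int_0^ta+o(1).
\]
So $a(t)$ increases to $a_*$. Uniformity follows from Dini's theorem.
\end{proof}

\section{Entropy and Heat Kernel Estimates}

The inequality \eqref{basicLS} concerns basic functions only. We first remove this restriction.

\begin{Lemma}\label{LS}
There is $\tau_0\geq1$ such that $\int f^2\log f^2\,dv\leq4\tau_0\int|\nabla f|^2dv+C$ for every function $f$ on $S$ with $\int f^2dv=1$.
\end{Lemma}
\begin{proof}
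We claim that each $\zeta\in\operatorname{Lie}\T$ has bounded length. Since $d(\eta(\zeta))=-\iota_\zeta d\eta$, we have $\zeta=\eta(\zeta)\xi$ at an extremum of $\eta(\zeta)$. The value there is therefore also a value of $\eta_0(\zeta)$, so $\eta(\zeta)$ is bounded. The flow of $J\zeta$ carries solutions of \eqref{flow} to solutions and scales $\Theta$. So, for a fixed constant $c$, the bounded function $\theta=(J\zeta)\psi-c=-2m\,\eta(\zeta)-c$ satisfies $\dot\theta=\square\theta+\theta$. Hence
\[
(\partial_t-\square)(|\partial\theta|^2+\theta^2)\leq-|\partial\theta|^2+2\theta^2 .
\]
The maximum principle bounds $|\partial\theta|$, which proves the claim.

Let $\bar f^2$ be the $\T$-average of $f^2$, and let $(\zeta_j)$ be a basis of $\operatorname{Lie}\T$. The logarithmic Sobolev inequality of $\T$, applied on each orbit and integrated, gives
\[
\int f^2\log(f^2/\bar f^2)\leq C\sum_j\int(\zeta_jf)^2\leq C\int|\nabla f|^2 .
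\]
Add \eqref{basicLS} for $\bar f$, and use $\int|\nabla\bar f|^2\leq\int|\nabla f|^2$.
\end{proof}

Until the end of \S4 we work on one time slice. Up to bounded terms, the Ricci tensor of $g$ is obtained from $\nabla^2u$ by contractions with $\Phi$, and $|\nabla\Phi|\leq C$. Integrating by parts, we get for every symmetric tensor $A$
\begin{equation}\label{Ric}
\Big|\int\langle Ric,A\rangle\,dv\Big|\leq C\int(|A|+|\nabla A|)\,dv .
\end{equation}
The same holds for compactly supported $A$ on the part $r\geq1/4$ of the cone. If the metric is multiplied by $s^{-2}\geq1$, then $C$ can be replaced by $Cs$.

For a probability density $v=(4\pi\tau)^{-N/2}e^{-f}$ on $S$ put
\[
\cW(v,\tau)=\int(\tau|\nabla f|^2+f-N)\,v,\qquad P=\int|2\tau\nabla^2f-g|^2\,v .
\]

\begin{prop}\label{mono}
If $\partial_\tau v=\Delta v$ and $0<\tau\leq\tau_0$, then $\dfrac{d\cW}{d\tau}\leq-\dfrac P{4\tau}+C\tau^{-1/2}$.
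\end{prop}
\begin{proof}
Ni's formula \cite{Ni} reads $d\cW/d\tau=-P/(2\tau)-2\tau\int Ric(\nabla f,\nabla f)v$. Let $I=\int|\nabla^2f|^2v$, so that $\tau^2I\leq C(P+1)$. The identity
\[
\int|\nabla f|^4v=\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)v
\]
gives $\int|\nabla f|^4v\leq CI$. Apply \eqref{Ric} to $A=v\,df\otimes df$. The Ricci term is at most
\[
C\tau\int\big(|\nabla f|^2+|\nabla f|^3+|\nabla f||\nabla^2f|\big)v\leq C\tau(I^{1/2}+I^{3/4})\leq C\tau^{-1/2}(P+1)^{3/4}.
\]
Young's inequality completes the proof.
\end{proof}

Running the heat equation from $\tau$ to $\tau_0$ and using Lemma~\ref{LS}, we find $\cW(v,\tau)\geq-C$ for all $v$ and all $\tau\leq\tau_0$. By \cite[Chapters 2, 3]{Dav}, this family of logarithmic Sobolev inequalities implies
\begin{equation}\label{Sob}
\|f\|_{L^{2N/(N-2)}}\leq C\|f\|_{W^{1,2}},
\end{equation}
and a Gaussian upper bound for the heat kernel $p_\tau$. Also \eqref{Sob} gives $\Vol B(x,s)\geq cs^N$ for $s\leq1$ \cite{SC}, and hence a diameter bound. An annulus in the cone is uniformly bi-Lipschitz to the product of $S$ with an interval, so it satisfies \eqref{Sob} with $2m$ in place of $N$.

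\begin{Lemma}\label{Moser}
Let $B$ be a unit ball for $s^{-2}g$ on $S$, with $s\leq1$, or for $s^{-2}\bar g$ on the cone, centred at a point with $r\geq2s$. Let $\gamma$ be a one-form with values in a Hermitian line bundle with connection, such that on $B\times[-1,0]$
\[
\tfrac12(\Delta-\partial_\tau)|\gamma|^2\geq|\nabla\gamma|^2+Ric(\gamma,\bar\gamma)-C|\gamma|^2 .
\]
Then $|\gamma|^2\leq C\iint|\gamma|^2$ at the centre at time $0$.
\end{Lemma}
\begin{proof}
Multiply by $\chi^2|\gamma|^{2q-2}$, where $\chi$ is a cutoff and $q\geq1$. By \eqref{Ric}, the integral of the Ricci term is at least
\[
-\tfrac12\int\chi^2|\gamma|^{2q-2}|\nabla\gamma|^2-Cq^2\int(\chi^2+|\nabla\chi|^2)|\gamma|^{2q}.
\]
So $|\gamma|^q$ satisfies the usual Caccioppoli inequality, with constants polynomial in $q$, and Moser's iteration applies.
\end{proof}

\begin{prop}\label{heat}
For $\tau\leq1$ and $\varrho=\dist(x,y)$,
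\[
c\tau^{-N/2}e^{-C\varrho^2/\tau}\leq p_\tau(x,y),\qquad p_\tau+\sqrt\tau|\nabla p_\tau|\leq C\tau^{-N/2}e^{-c\varrho^2/\tau}.
\]
Moreover $\Vol B(x,s)\leq Cs^N$, and the scale invariant $L^2$ Poincar\'e inequality holds on balls. For $v=p_\tau(x,\cdot)$, writing $P=P_x(\tau)$, we have
\begin{equation}\label{pinch}
\tau\int|\nabla f|^2v\leq C,\qquad\int_0^1P_x(\tau)\frac{d\tau}\tau\leq C .
\end{equation}
\end{prop}
\begin{proof}
The gradient bound follows from Lemma~\ref{Moser} for $dp_\tau$, the Caccioppoli inequality, the upper bound, and $\int p_\tau=1$. For the heat kernel $\cW\to0$ as $\tau\to0$. So Proposition~\ref{mono} gives $\cW\leq C$ and the second part of \eqref{pinch}. The first part follows because $f\geq-C$. Also $\int fv\leq C$, so Jensen's inequality gives $p_{2\tau}(x,x)=\int v^2\geq c\tau^{-N/2}$. By the gradient bound, this lower bound persists for $\varrho\leq c\sqrt\tau$. This gives the upper volume bound and, by chaining, the Gaussian lower bound. Two-sided Gaussian bounds imply the Poincar\'e inequality \cite[Chapter 5]{SC}.
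\end{proof}

\section{Peak Functions and the Proof of Theorem~\ref{partial}}

\begin{definition}
A scale $s$ is \emph{$\delta$-good} at $x\in S$ if $s\leq\delta$ and $P_x(s^2/2)\leq\delta^2$.
\end{definition}

By \eqref{pinch}, the scales in $(0,1)$ which are not $\delta$-good at $x$ have $ds/s$-measure at most $C(\delta)$.

Fix $x$ and $s$, and put $\tau=s^2/2$. We work on the cone with the metric $g_s=s^{-2}\bar g$. Let $\varrho$ be the distance from $x\in\{r=1\}$, and let $B_R=\{\varrho<R\}$. With $p_\tau(x,\cdot)=(4\pi\tau)^{-N/2}e^{-f}$, define
\[
b=f+(r-1)^2/2s^2 .
\]
We compute $s^2\nabla^2b-\bar g=(s^2\nabla_g^2f-g)+(1-r)g-s^2r^{-1}(dr\otimes df+df\otimes dr)$. So if $s$ is $\delta$-good and $\delta R\leq1/2$, Proposition~\ref{heat} gives on $B_R$
\begin{equation}\label{b}
\begin{gathered}
c\varrho^2-C\leq b\leq C\varrho^2+C,\qquad|\nabla b|\leq C_R,\\
\int_{B_R}(1+|\nabla b|^2)e^{-b}\leq C,\qquad\int_{B_R}|\nabla^2b-g_s|^2e^{-b}\leq C\delta^2 .
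\end{gathered}
\end{equation}
Here and below only the constants $C_R$ depend on $R$.

\begin{Lemma}\label{forms}
For each $R\geq8$ there is $\delta>0$ with the following property. If $s$ is $\delta$-good and $\alpha$ is a smooth real one-form in $L^2(B_R)$, then there is a real function $h$ with
\[
\int_{B_{R/2}}|\alpha-dh|^2e^{-b}\leq32e^{R/4}\int_{B_R}|d\alpha|^2e^{-b}+4e^{-R/4}\int_{B_R}|\alpha|^2e^{-b}.
\]
\end{Lemma}
\begin{proof}
Let $d_b^*$ be the adjoint of $d$ for the weight $e^{-b}$. We claim that one-forms $\gamma$ with compact support in $B_R$ satisfy
\begin{equation}\label{gap}
\tfrac12\int|\gamma|^2e^{-b}\leq\int(|d\gamma|^2+|d_b^*\gamma|^2)e^{-b}.
\end{equation}
Normalize $\int(|\gamma|^2+|\nabla\gamma|^2)e^{-b}=1$, and put $A=\nabla^2b-g_s$. By Bochner's formula the right side equals $1+\int(Ric+A)(\gamma,\gamma)e^{-b}$. The Ricci term is bounded by $C_Rs$, by \eqref{Ric}. Let $\kappa$ be the piecewise linear function of $|\gamma|$ which is $0$ for $|\gamma|\leq K$ and $1$ for $|\gamma|\geq2K$. By \eqref{b},
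\[
\Big|\int(1-\kappa)A(\gamma,\gamma)e^{-b}\Big|\leq CK\delta .
\]
In the remaining term we integrate $\nabla^2b$ by parts. The Sobolev inequality bounds $\gamma$ in $L^q$ for $q=2m/(m-1)>2$, so
\[
\Big|\int\kappa A(\gamma,\gamma)e^{-b}\Big|\leq C_R\int_{|\gamma|\geq K}|\gamma|(|\gamma|+|\nabla\gamma|)\leq C_RK^{1-q/2}.
\]
Choosing $K$ large and then $\delta$ small proves \eqref{gap}.

Let $h\in W_0^{1,2}(B_R)$ minimize the $L^2(e^{-b})$ norm of $\beta=\alpha-dh$. Then $h$ is smooth in $B_R$ and $d^*_b\beta=0$. Put $\chi=e^{-\varrho/4}-e^{-R/4}$, so that $|\nabla\chi|^2\leq\frac18(\chi^2+e^{-R/2})$. By approximation \eqref{gap} applies to $\chi\beta$, and gives
\[
\tfrac12\int\chi^2|\beta|^2e^{-b}\leq2\int|d\alpha|^2e^{-b}+\tfrac14\int(\chi^2+e^{-R/2})|\beta|^2e^{-b}.
\]
The lemma follows, since $\chi\geq\frac12e^{-R/8}$ on $B_{R/2}$ and the norm of $\beta$ is at most that of $\alpha$.
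\end{proof}

Let $d^c=\frac i2(\dbar-\partial)$ and $\alpha_0=d^c(r^2/2)$, so that $d\alpha_0=\omega$. In the unscaled metric $\bar g$, put
\[
e(s)=s^{-2m-2}\inf_h\int_{B(x,s)}|\alpha_0-dh|^2 .
\]

\begin{Lemma}\label{excess}
We have $e(s)\leq C$ for all $s\leq1/2$.
\end{Lemma}
\begin{proof}
Clearly $e(s)\leq Cs^{-2}$, and $e(s')\leq(s/s')^{2m+2}e(s)$ for $s'\leq s$. If $s$ is $\delta(R)$-good, Lemma~\ref{forms} applied to the forms $s^{-2}(\alpha_0-dh)$ gives
\[
e(s)\leq C_R+CR^{2m+2}e^{-R/4}e(Rs).
\]
Fix $R$ so that the last coefficient is at most $\frac12\cdot4^{-2m-2}$, and let $s_j=(2R)^{-j}$. If $[s_{j+1},2s_{j+1}]$ contains a good scale, then $e(s_{j+1})\leq C+\frac12e(s_j)$. The number of other indices $j$ is bounded, and for them $e(s_{j+1})\leq Ce(s_j)$.
\end{proof}

Let $\phi=r^2/2s^2$, so that $\ddb\phi$ is the K\"ahler form of $g_s$. Write $|F|_s=|F|e^{-\phi/2}$ and $\|F\|_{(s)}^2=\int_X|F|_s^2\,dv_{g_s}$. A holomorphic function is a section of the trivial bundle with metric $e^{-\phi}$, whose curvature is parallel. Moser's iteration, and Lemma~\ref{Moser} for the covariant derivative of this section, give
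\begin{equation}\label{mv}
|F|_s^2(y)+\big|\nabla|F|_s\big|^2(y)\leq C\int_{B_{g_s}(y,1)}|F|_s^2\qquad\text{if }r(y)\geq2s .
\end{equation}

\begin{prop}\label{peak}
There are $c,C>0$ with the following property. For each $\epsilon>0$ there are $R,\delta$ such that, if $s$ is $\delta$-good at $x$, some $F\in\bigoplus_{k\leq20/s^2}\cR_k$ satisfies
\[
\|F\|_{(s)}\leq C,\qquad|F|_s(x)\geq c,\qquad|F|_s\leq\epsilon\ \text{ on }\{2s\leq r\leq2\}\setminus B_R .
\]
\end{prop}
\begin{proof}
Let $\alpha=d^c(\phi-b)$. By \eqref{b}, $\int_{B_R}|d\alpha|^2e^{-b}\leq C\delta^2$. By \eqref{b} and Lemma~\ref{excess} at the scale $Rs$, there is $h_0$ with $\int_{B_R}|\alpha-dh_0|^2e^{-b}\leq CR^{2m+2}$. Lemma~\ref{forms}, applied to $\alpha-dh_0$, gives $h$ with
\[
\int_{B_{R/2}}|\alpha-dh|^2e^{-b}\leq Ce^{R/4}\delta^2+CR^{2m+2}e^{-R/4}.
\]
Let $\chi$ be a cutoff supported in $B_{R/2}$ and equal to $1$ on $B_{R/4}$. Put $F_0=\chi e^{(\phi-b)/2+ih}$. Then $|F_0|_s=\chi e^{-b/2}$ and
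\[
\dbar F_0=e^{(\phi-b)/2+ih}\big(\dbar\chi-i\chi(\alpha-dh)^{0,1}\big).
\]
So $\|\dbar F_0\|_{(s)}$ is as small as we wish if $R$ is large and then $\delta$ is small. The manifold $X\setminus o$ carries a complete K\"ahler metric, $\Theta$ has zero Ricci form, and $u$ is bounded. H\"ormander's estimate \cite[VIII.6]{Dem} for the measure $e^{-\phi}\Theta$ therefore gives a holomorphic $F$ with $\|F-F_0\|_{(s)}\leq C\|\dbar F_0\|_{(s)}$. It extends over $o$ by normality.

Thus $\|F\|_{(s)}\leq C$, and $|F|_s$ is small outside $B_R$ by \eqref{mv}. On $B_1$ the function $|F|_s$ is $C$-Lipschitz and is $L^2$-close to $e^{-b/2}\geq c$. The lower volume bound gives $|F|_s(x)\geq c/2$.

Finally, let $F'$ be the sum of the homogeneous components of $F$ of degree greater than $20/s^2$. The components are orthogonal on each level set of $r$, so
\[
\int_{r\leq3}|F'|^2\leq4^{-20/s^2}\int_{r\leq6}|F|^2\leq C\,4^{-20/s^2}e^{18/s^2}.
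\]
This tends to zero with $s$. By \eqref{mv} we may replace $F$ with $F-F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{partial}]
The volume bounds were proved in \S3. Fix a small $\delta$. Every $x$ has a $\delta$-good scale $s\geq s_0(\delta)>0$. The function of Proposition~\ref{peak} has $|F(x)|\geq ce^{1/(4s^2)}$, while $|F(o)|\leq\sup_{r=1/2}|F|\leq Ce^{1/(16s^2)}$. So $F-F(o)$ has modulus at least $1$ at $x$. Its norm in $L^2(S)$ is bounded, and its degrees lie in $(0,20/s_0^2]$.
\end{proof}

\section{Compactness and the Structure of the Limit}

For $f\in\cR_k$ let $\|f\|_t^2=\int_{r=1}|f|^2d\nu$, computed at time $t$. By \eqref{mv} and \eqref{MA},
\begin{equation}\label{norms}
\sup_{r=1}(|f|+|\nabla f|)\leq C_k\|f\|_t,\qquad(\|f\|^2)'=-\Big(1+\frac km\Big)\int\psi'|f|^2d\nu ,
\end{equation}
where the prime denotes the derivative in $t$ or in $\sigma$.

Put $D=(m+2)D_0$. An orthonormal basis of each $\cR_k$, $0<k\leq D$, defines a $\T$-equivariant map $G:X\to\C^M$ with $c\leq|G|\leq C$ on $\{r=1\}$. It is unique up to the maximal compact subgroup $\cK$ of $\cG=\prod_{0<k\leq D}GL(\dim\cR_k,\C)$.

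\begin{Lemma}\label{Skoda}
Every $f\in\cR_k$ is a homogeneous polynomial in the components of $G$, with coefficients bounded by $C_k\|f\|_t$.
\end{Lemma}
\begin{proof}
Let $\mathbf f=(f_j)$ consist of the components of degree at most $D_0$, so that $|\mathbf f|\geq c\min(1,r^{D_0})$. Let $k>D$. Skoda's division theorem \cite[VIII.9]{Dem} on the Stein manifold $\{f_1\neq0\}$ gives $f=\sum f_jh_j$ with
\[
\int\sum|h_j|^2|\mathbf f|^{-2m-2}e^{-r^2}\Theta\leq(m+1)\int|f|^2|\mathbf f|^{-2m-4}e^{-r^2}\Theta\leq C_k\|f\|_t^2 .
\]
The $h_j$ are locally $L^2$, so they extend to $X$. Their components of degree $k-\deg f_j$ have norm at most $C_k\|f\|_t$. Now use induction on the degree.
\end{proof}

So $G$ is an embedding, and $G(X)$ is a point of the multigraded Hilbert scheme $\Hilb$ of ideals with the Hilbert function of $\cR$. This is a closed subscheme of a product of Grassmannians \cite{HS}.

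Take any sequence $(\sigma_i,t_i)$ with $t_i\to\infty$, and call the corresponding Sasaki manifolds $S_i$. By the volume bounds and \eqref{norms}, after passing to a subsequence we have the following.
\begin{itemize}
\item $S_i\to S_\infty$ in the measured Gromov-Hausdorff sense.
\item $G_i$ converges to a continuous proper map $G_\infty$ from the cone over $S_\infty$ to $\C^M$.
\item $W_i=G_i(X)$ converges to a point $W$ of $\Hilb$.
\end{itemize}

\begin{Lemma}
The scheme $W$ is reduced, and $G_\infty$ is a homeomorphism onto $W$.
\end{Lemma}
\begin{proof}
The ideal of $W$ vanishes on the image of $G_\infty$. By Lemma~\ref{Skoda}, orthonormal bases of $\cR_k$ subconverge to polynomials in $G_\infty$, and these are still orthonormal. So the ideal of the image has codimension at least $\dim\cR_k$ in degree $k$, and the two ideals agree. The universal family over $\Hilb$ is flat, hence open. So each point of $W$ is a limit of points of $W_i$, and $G_\infty$ is onto.

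Only the vertex maps to $0$. Given two other distinct points $x,y$, we may dilate so that $r(y)\leq r(x)=1$. Apply Proposition~\ref{peak} on $S_i$, with $\epsilon<c$, at good scales which are small and bounded below. The limit is a polynomial $F$ with $|F(y)|<|F(x)|$. So $G_\infty$ is injective.
\end{proof}

We identify $W$ with the cone over $S_\infty$, and put $W^\circ=W_{\rm reg}\setminus0$ and $S^\circ=S_\infty\setminus\Sigma$. By flatness, $W_i\to W$ smoothly and with multiplicity one near each point of $W^\circ$. In particular $W$ has pure dimension $m$. We transplant objects from compact subsets of $W^\circ$ to $W_i$ by the normal projection in $\C^M$, followed by the radial projection when we deal with links. These maps are $\T$-equivariant.

\begin{Lemma}\label{smooth}
A subsequence of the flows $\psi(t_i+t)$ converges in $C^\infty_{\rm loc}(W^\circ\times\mathbb R)$ to a solution of the Sasaki-Ricci flow. The forms $\Omega$ converge to a nowhere vanishing holomorphic form on $W^\circ$.
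\end{Lemma}
\begin{proof}
Work in a small chart of $W_i$ near a point of $W^\circ$, with $t$ in a bounded interval. Since $\dot\psi$ is bounded, \eqref{norms} gives $\omega_{\rm Euc}\leq C\omega(t_i+t)$. Write $\Theta=e^{h_i}dv_z$, where $dv_z$ is Lebesgue measure in the chart. The function $h_i$ is pluriharmonic and bounded below, and $\int e^{h_i}dv_z\leq C$. By Harnack's inequality it is locally bounded. As $\omega^m=m!\,e^u\Theta$, the metrics $\omega(t_i+t)$ are locally uniformly equivalent to $\omega_{\rm Euc}$.

On a complex hypersurface transverse to $\xi$, the forms $\hat\omega$ are thus solutions of the K\"ahler-Ricci flow which are uniformly equivalent to a Euclidean metric. By Sherman and Weinkove \cite[Corollary 1.2]{SW}, all their derivatives are bounded in the interior. Elliptic estimates for $\ddb\psi=\hat\omega$ and the flow equation finish the proof.
\end{proof}

We keep the notation $\psi,u,\Theta,\nu$ on the limit. The Sobolev inequalities pass to functions with compact support in the regular part.

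\begin{Lemma}\label{Mink}
If $q=\dim_\C W_{\rm sing}$, the $s$-neighbourhood $\Sigma_s$ of $\Sigma$ has measure at most $Cs^{2m-2q}$.
\end{Lemma}
\begin{proof}
By the volume bounds and the cone structure, it suffices to show that a $3s$-separated set $y_1,\dots,y_K$ in $W_{\rm sing}\cap\{1\leq r\leq2\}$ has $K\leq Cs^{-2q}$. Approximate the points in $W_i$. The bad scales at each point have bounded $ds/s$-measure. So, by Fubini's theorem, there is $s'\in[cs,s]$ such that $s'/r(y_j)$ is good at the radial projection of $y_j$ for at least half of the indices. Discard the others.

Dilate the functions of Proposition~\ref{peak} and let $i\to\infty$ along a subsequence. We get polynomials $F_j$ of degree at most $Cs^{-2}$, for which the matrix $A_{jl}=F_j(y_l)e^{-r(y_l)^2/4s'^2}$ has $A_{jj}\geq c$. By \eqref{mv}, applied on disjoint balls, $\sum_l|A_{jl}|^2\leq C$. Hence
\[
c^2K^2\leq|\operatorname{tr}A|^2\leq\operatorname{rank}A\cdot\sum_{j,l}|A_{jl}|^2\leq CK\operatorname{rank}A .
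\]
The restrictions to $W_{\rm sing}$ of the polynomials of degree at most $Cs^{-2}$ form a space of dimension at most $Cs^{-2q}$. This bounds the rank.
\end{proof}

Since $W$ is reduced, $q\leq m-1$. Let $\chi_s$ be $0$ on $\Sigma_{s^2}$, $1$ outside $\Sigma_s$, and linear in $\log\dist(\cdot,\Sigma)$ in between. It is basic, and $\int|\nabla\chi_s|^2\to0$ as $s\to0$.

\begin{prop}\label{normal}
The variety $W$ is normal and log terminal.
\end{prop}
\begin{proof}
Let $f$ be a homogeneous element of degree $k$ of the normalization of $\C[W]$. It is holomorphic on $W^\circ$, $k\geq0$, and $|f|\leq Cr^k$. Multiply it by $\chi_s$ and by radial cutoffs near $0$ and $\infty$, and transplant it to $W_i$. If the cutoffs are removed slowly, $\dbar$ of the result tends to zero in $L^2(e^{-r^2/2}\Theta)$. H\"ormander's estimate gives holomorphic functions on $W_i$, bounded in this space and converging to $f$ on $W^\circ$. Their $\cR_k$-components have the same properties, by equivariance. By Lemma~\ref{Skoda}, $f$ is a polynomial. So $W$ is normal.

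The limit of $\Omega$ trivializes $lK_W$ on $W^\circ$, and $|\Omega|^{2/l}$ has finite mass on bounded sets. This characterizes log terminal singularities \cite[\S6]{EGZ}.
\end{proof}

Being normal and connected, $W$ is irreducible. So $S^\circ$ is connected and dense. Also $q\leq m-2$, so
\begin{equation}\label{cod4}
\mu(\Sigma_s)\leq Cs^4,\qquad\int|\nabla\chi_s|^4\to0 .
\end{equation}

\begin{prop}\label{completion}
$S_\infty$ is the metric completion of the Riemannian manifold $S^\circ$.
\end{prop}
\begin{proof}
Let $d^\circ$ be the Riemannian distance of $S^\circ$. We must show that $d^\circ(x,y)\leq\dist(x,y)$. Put $v=\min(d^\circ(x,\cdot),d^\circ(x,y))$. Transplanting $\chi_sv$, with $s\to0$ slowly, gives functions $v_i$ on $S_i$ with $(|\nabla v_i|-1)_+\to0$ in $L^2$. The maximal function of $|\nabla v_i|^2$ is at most $4$ outside a set whose measure tends to zero. Outside that set $v_i$ is $C$-Lipschitz, by the Poincar\'e inequality. Replacing $v_i$ by a Lipschitz extension, we may assume in addition that $|\nabla v_i|\leq C$. Then $v_i\to v$ locally uniformly on $S^\circ$.

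Let $v_i(\tau)$ solve the heat equation on $S_i$. Proposition~\ref{heat} gives $|\nabla v_i(\tau)|\leq C$ and $|v_i(\tau)-v_i|\leq C\sqrt\tau$. Integrate Bochner's formula against the heat kernel, apply \eqref{Ric}, and absorb the Hessian term. At any point $z$ we get
\[
|\nabla v_i(\tau)|^2(z)\leq\int p_\tau(z,\cdot)|\nabla v_i|^2+C\int_0^\tau\!\!\int(p_{\tau'}+|\nabla p_{\tau'}|)(z,\cdot)\,d\tau'\leq1+o(1)+C\sqrt\tau .
\]
Letting $i\to\infty$ and then $\tau\to0$ gives $|v(x)-v(y)|\leq\dist(x,y)$.
\end{proof}

\section{The Soliton Equation}

Put $w=u-a-Lu=\square u-|\partial u|^2+u-a$. This function is bounded.

\begin{prop}\label{soliton}
The limit flow satisfies $w=0$ and $\nabla\nabla u=0$. There is a real holomorphic field $Y$ on $W^\circ$, commuting with $\xi$, with $Y\psi=u-a_*$ and $JY\psi=0$ for all $t$. If (M) holds, then $u=0$.
\end{prop}
\begin{proof}
The Cauchy-Schwarz inequality for $Q$ gives $|\int wh\,d\nu|^2\leq\dot a\int|\partial h|^2d\nu$ for real basic $h$. By Proposition~\ref{astar}, $\int_{t_i-K}^{t_i+K}\dot a\to0$ for each $K$. Take $h=\chi w$, with $\chi$ a transplanted basic cutoff, and use Lemma~\ref{smooth}. This shows that $w=0$ in the limit. The standard identities
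\[
(\partial_t-\square)\square u=\square u-|\partial\dbar u|^2,\qquad(\partial_t-\square)|\partial u|^2=|\partial u|^2-|\partial\dbar u|^2-|\nabla\nabla u|^2
\]
give $(\partial_t-\square)(w+a)=w+|\nabla\nabla u|^2$. In the limit $w+a=a_*$, so $\nabla\nabla u=0$.

Let $V$ be the holomorphic field with $V\psi=u-a_*$, and let $Y=\operatorname{Re}V$. Since $w=0$ we have $\dot u=|\partial u|^2=Vu$. Differentiating $V\psi=u-a_*$ in $t$ then gives $\dot V\psi=0$, so $\dot V=0$.

The derivative of the Mabuchi energy along the flow is a negative multiple of $\int|\partial u|^2d\mu$. So under (M) the limit has $\partial u=0$.
\end{proof}

This proves Theorem~\ref{main} {\it(i)--(iii)} along the subsequence. As the original sequence was arbitrary and $\Sigma$ has measure zero, we also get
\begin{equation}\label{wLp}
\|w(t)\|_{L^p}\to0\quad\text{for all }p<\infty,\text{ uniformly in }\sigma .
\end{equation}

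By normality, a holomorphic field on $W^\circ$ commuting with $\xi$ is a derivation of $\C[W]$ preserving degrees. Thus $\aut(W)$ is the Lie algebra of the stabilizer of $W$ in $\cG$. In particular $Y$ is linear, and $\psi(t)=\exp(tY)^*\psi(0)$. Since $JY$ preserves $\psi$ and $\nu$, the operator $\Lambda=-Y$ is self-adjoint on each $\C[W]_k$. If $f_i\in\cR_k$ converge to $f\in\C[W]_k$, then
\begin{equation}\label{growth}
\|f_i\|_{t_i+t}\to\|e^{t\Lambda}f\|\qquad\text{for every }t .
\end{equation}

\section{Holomorphic Vector Fields on the Limit}

\begin{Lemma}\label{bounded}
Every $V\in\aut(W)$ has bounded length on $S^\circ$.
\end{Lemma}
\begin{proof}
Work on an annulus in $W^\circ$. Let $h=1+\log(1+|V|^2)$, and let $\Pi$ be the orthogonal projection of $\C\oplus T^{1,0}W^\circ$ onto the holomorphic line spanned by $(1,V)$. The Chern-Weil formula gives $\Delta h=c_1|\nabla\Pi|^2-c_2\operatorname{tr}(Ric\circ\Pi)$, with universal $c_1,c_2>0$. Since $Ric=-\ddb u$ and $|\nabla u|\leq C$, it follows that
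\[
\Delta h\geq\operatorname{div}B-C,\qquad|B|\leq C .
\]
From $\omega_{\rm Euc}\leq C\omega$ we get $\omega\leq C(\Theta/\omega_{\rm Euc}^m)\,\omega_{\rm Euc}$. As $V$ is linear, $h\leq C+|\log(\Theta/\omega^m_{\rm Euc})|$. On a log resolution the right side has logarithmic singularities, and $\Theta$ has density in $L^{1+\epsilon}$ because $W$ is log terminal. So $h\in L^p$ for all $p<\infty$. By \eqref{cod4}, $\int|\nabla\chi_s|^2h^p\to0$. The cutoff $\chi_s$ can therefore be removed from each Caccioppoli inequality for powers of $h$, and Moser's iteration bounds $h$ on a smaller annulus.
\end{proof}

On $W$, a volume form $|\Omega|^{2/l}$ with $\Omega$ nowhere zero, homogeneous of degree $2m$, is unique up to scale. Indeed, the ratio of two is dilation invariant, and is continuous at $0$ by normality. So automorphisms scale $\Theta$. Differentiating $\int_{\psi\leq0}\Theta$ along the flow of a real field $Z$ in $\aut(W)$, we find
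\begin{equation}\label{div}
\mathcal L_Z\Theta=\Big(\int Z\psi\,d\nu\Big)\Theta .
\end{equation}
Let $H\subset\cG$ be the group of automorphisms of $W$ which commute with $Y$.

\begin{Lemma}\label{reductive}
A bounded basic function $f$ on $S^\circ$ with $Lf=f$ satisfies $\bar\nabla\bar\nabla f=0$. The group $H$ is reductive.
\end{Lemma}
\begin{proof}
By the Caccioppoli inequality and \eqref{cod4}, $\int_{\Sigma_{2s}\setminus\Sigma_s}|\nabla f|^2\leq Cs^{-2}\mu(\Sigma_{4s})\leq Cs^2$. Pairing \eqref{Lid} with $\chi_s^2\dbar f$, we obtain
\[
\int\chi_s^2|\bar\nabla\bar\nabla f|^2d\nu\leq C\int|\nabla\chi_s|^2|\nabla f|^2\leq C/|\log s|\to0 .
\]
Let $V\in\operatorname{Lie}H$ and $\theta=V\psi$. Then $\theta$ is bounded, by Lemma~\ref{bounded}, and is $JY$-invariant. By \eqref{Lid}, $L\theta-\theta$ is holomorphic of degree zero, hence constant. On $JY$-invariant functions $L=-\square+Y$ is a real operator. By the first part, $\bar\theta$ also comes from an element of $\operatorname{Lie}H$. Fields with real $\theta$ are Hermitian matrices, as we saw for $Y$. So $\operatorname{Lie}H$ is spanned by Hermitian matrices, and $H$ is reductive.
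\end{proof}

\begin{Lemma}\label{local}
Let $\psi_j$ be potentials on $W$ of solitons isomorphic to limits of the flow, all with the soliton field $Y$. If $\psi_j-\psi\to0$ uniformly, then $\psi_j$ lies in the $H$-orbit of $\psi$ for large $j$.
\end{Lemma}
\begin{proof}
After dilations tending to the identity, all the $\psi_j$ have the volume form $\Theta$. Let $H_1\subset H$ be the subgroup preserving $\Theta$. The function $h\mapsto\sup|h^*\psi_j-\psi|$ is proper on $H_1$, since the link spans $\C^M$. So we may assume that it attains its minimum $\epsilon_j$ at $h=1$. Suppose that $\epsilon_j>0$ along a subsequence.

By \eqref{MA}, $\varphi_j=\psi_j-\psi$ satisfies $\log(\hat\omega_j^n/\hat\omega^n)=Y\varphi_j-\varphi_j$. By concavity,
\[
\square_j\varphi_j\leq Y\varphi_j-\varphi_j\leq\square\varphi_j .
\]
The field $Y$ is uniformly bounded in each metric. Moser's iteration with the cutoffs $\chi_s$, applied to $\varphi_j$ in one metric and to $-\varphi_j$ in the other, gives
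\begin{equation}\label{supL2}
\sup|\varphi_j|\leq C\|\varphi_j\|_{L^2(\nu)} .
\end{equation}
The proof of Lemma~\ref{smooth} applies to the self-similar flows of the $\psi_j$, so $\psi_j\to\psi$ locally smoothly. Hence a subsequence of $\varphi_j/\epsilon_j$ converges locally smoothly to a bounded, real, $JY$-invariant function $f$ with $Lf=f$. Since $\int e^{-\varphi_j}d\nu=1$, we have $\int f\,d\nu=0$. By Lemma~\ref{reductive} and \eqref{div}, $f=Z\psi$ for a real field $Z$ generating a subgroup of $H_1$.

The functions $\epsilon_j^{-1}(\psi_j-\exp(\epsilon_jZ)^*\psi)$ are bounded, and tend to zero pointwise on $S^\circ$. By \eqref{supL2} for this pair of solitons, they tend to zero uniformly. This contradicts the minimality of $\epsilon_j$.
\end{proof}

\section{Uniqueness of the Limit and the Proof of Theorem~\ref{main}}

Let $\cM$ be the set of pairs $(W,S_\infty)$ obtained from all sequences $(\sigma_i,t_i)$ with $t_i\to\infty$ and all choices of orthonormal bases. We use the topology of $\Hilb$ for $W$, and the Hausdorff topology for $S_\infty\subset\C^M$. The pair determines $\psi$, and hence the soliton. The set $\cM$ is a decreasing intersection of compact connected sets, so it is compact and connected. We must show that it is a single $\cK$-orbit.

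By \eqref{growth}, $e^{2\Lambda}$ is the limit of the Gram matrices of the coordinate functions at the times $t_i+1$. A diagonal argument shows that $Y$ is continuous on $\cM$.

\begin{Lemma}\label{spectrum}
The spectrum of $\Lambda$ on each $\C[W]_k$, with multiplicities, is constant on $\cM$.
\end{Lemma}
\begin{proof}
By connectedness it suffices to show that only countably many diagonal matrices $Y$ occur. Let $\T'$ be the diagonal torus generated by $\T$ and $JY$, with Lie algebra $\mathfrak t'$. It preserves $\psi$. There are countably many possibilities for $\T'$, the $\T'$-graded Hilbert series of $W$, and the weight of $\Omega$. We show that these data determine $Y$, following \cite{MSY,DS2}.

By Lemma~\ref{bounded}, $\frac12\leq\eta(\xi')\leq2$ for $\xi'\in\mathfrak t'$ near $\xi$. The contact form $\eta/\eta(\xi')$ defines a Sasaki structure on $S^\circ$ with Reeb field $\xi'$ and volume $\int\eta(\xi')^{-m}dv$. Its radial function equals $1$ on $S_\infty$ and is continuous on $W$. If $\xi'$ is rational, this function defines a continuous semipositive metric on the ample $\mathbb Q$-line bundle of the projective quotient of $W\setminus0$. The Monge-Amp\`ere measure of such a metric does not charge subvarieties, and its mass is the degree. So $\int\eta(\xi')^{-m}dv$ is determined by the Hilbert series for rational $\xi'$, and by continuity for all $\xi'$ near $\xi$. Differentiating at $\xi$, we see that the moments of the bounded map $\eta:S^\circ\to(\mathfrak t')^*$ are determined. Hence so is the strictly convex function
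\[
\zeta\mapsto\int e^{-2m\eta(\zeta)}d\mu .
\]
Let $\mathfrak t_0\subset\mathfrak t'$ be the kernel of the weight of $\Omega$. By \eqref{div}, $\zeta\in\mathfrak t_0$ if and only if $\int\eta(\zeta)e^{-u}d\mu=0$. Since $u-a_*=2m\,\eta(JY)$, the field $JY$ lies in $\mathfrak t_0$ and is the unique critical point of this function on $\mathfrak t_0$.
\end{proof}

\begin{Lemma}\label{filtration}
Fix $k$ and a number $c$ outside the spectrum of $\Lambda$ on $\C[W]_k$. The space
\[
F^c=\{f\in\cR_k:\|f\|_t=O(e^{ct})\}
\]
is independent of $\sigma$. Along any sequence defining a point of $\cM$, it converges to the sum of the eigenspaces of $\Lambda$ with eigenvalues less than $c$.
\end{Lemma}
\begin{proof}
Let $q$ be the number of such eigenvalues, and put $A_t(f)=\|f\|_{t+1}^2-e^{2c}\|f\|_t^2$. By \eqref{growth} and Lemma~\ref{spectrum}, there is $t_0$, independent of $\sigma$, such that for $t\geq t_0$ the form $A_t$ is non-degenerate of index $q$, and $A_{t+1}\geq e^{2c}A_t$. Indeed, the limits of $A_{t+1}-e^{2c}A_t$ are the positive definite forms $\|(e^{2\Lambda}-e^{2c})f\|^2$.

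So the sequence $e^{-2cj}\|f\|^2_{t+j}$, $j\geq0$, is convex, and it is bounded exactly when it is non-increasing. Hence $A_t\leq0$ on $F^c$, and $\dim F^c\leq q$. A limit as $j\to\infty$ of maximal negative subspaces of $A_{t+j}$ lies in $F^c$, so $\dim F^c=q$. On any limit of the spaces $F^c$ we have $\|e^{j\Lambda}f\|\leq e^{cj}\|f\|$ for all $j\geq0$. This proves the second statement.

We now write $F_\sigma$ for $F^c$. Choose $c'>c$ so that $[c,c']$ misses the spectrum. By the second statement and \eqref{growth}, the quotient norm on $\cR_k/F_\sigma$ grows by a factor at least $e^{c'}$ in unit time, for large $t$ and uniformly in $\sigma$. In terms of a fixed norm $|\cdot|$ on $\cR_k$, we therefore have
\begin{equation}\label{dich}
\|f\|_{\sigma,t}\leq Ce^{ct}|f|\quad(f\in F_\sigma),\qquad e^{c't}\dist(f,F_\sigma)\leq C\|f\|_{\sigma,t}\quad(f\in\cR_k).
\end{equation}

The function $\vartheta=\partial_\sigma\psi$ satisfies $\int\vartheta\,d\nu=0$ and $\dot\vartheta=\square\vartheta+\vartheta-\partial_\sigma a$. Using $\partial_t\,d\nu=(a-u)d\nu$, integration by parts and \eqref{Sob}, we get
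\[
\frac d{dt}\int\vartheta^2d\nu=-2Q(\vartheta)-\int w\vartheta^2d\nu\leq-2Q(\vartheta)+C\|w\|_{L^{N/2}}\Big(Q(\vartheta)+\int\vartheta^2d\nu\Big).
\]
By \eqref{wLp}, $\|\vartheta\|_{L^2}\leq C_\epsilon e^{\epsilon t}$ for every $\epsilon>0$. By \eqref{norms}, the norms $\|\cdot\|_{\sigma,t}$ and $\|\cdot\|_{\sigma',t}$ are then uniformly equivalent when $|\sigma-\sigma'|=e^{-\epsilon t}$. For this $t$, \eqref{dich} gives
\[
\dist(F_\sigma,F_{\sigma'})\leq C_\epsilon e^{-(c'-c)t}=C_\epsilon|\sigma-\sigma'|^{(c'-c)/\epsilon}.
\]
For small $\epsilon$ the exponent exceeds one, so $F_\sigma$ is constant.
\end{proof}

Fix a diagonal matrix $Y_0$ which occurs on $\cM$. Let $\cM_0$ be the subset where $Y=Y_0$, and let $\cG_0$ be the centralizer of $Y_0$ in $\cG$. By Lemma~\ref{spectrum}, $\cM=\cK\cdot\cM_0$.

\begin{Lemma}\label{orbit}
There is a $\cG_0$-orbit $O\subset\Hilb$ whose closure contains $W$ for every $(W,S_\infty)\in\cM_0$.
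\end{Lemma}
\begin{proof}
By \eqref{norms}, $\|ff'\|_t\leq C\|f\|_t\|f'\|_t$ in fixed degrees. So the filtration of $\cR$ by exponential growth rate is multiplicative. Let $\bar\cR$ be the associated bigraded ring, which is independent of $\sigma$. Along a sequence defining $W$, choose orthonormal bases of the $\cR_k$ adapted to the filtration. By Lemma~\ref{filtration} they subconverge to eigenbases of $\Lambda$.

The structure constants of $\cR$ in these bases converge to those of $\C[W]$. The structure constants of $\bar\cR$ are obtained by deleting those which do not respect the second grading. The deleted constants tend to zero, because $\Lambda$ is a derivation. So in each degree the induced maps $\C[z]\to\bar\cR$ converge to the surjection $\C[z]\to\C[W]$. It follows that $\bar\cR$ is generated in degrees at most $D$, and that the resulting embeddings of $\operatorname{Spec}\bar\cR$ converge to a $\cG_0$-translate of $W$. All embeddings by bihomogeneous bases lie in one $\cG_0$-orbit.
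\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $(W,S_\infty)\in\cM_0$ whose stabilizer $H\subset\cG_0$ has the least possible dimension. We claim that $W\in\overline{\cG_0W'}$ for every $W'\in\overline O$ near $W$. This is the slice argument of \cite{DS2}. Embed $\Hilb$ equivariantly in a projective space $\mathbb P$. Since $H$ is reductive, there is an affine chart centred at $W$ on which $H$ acts linearly, and an $H$-invariant complement $U$ in it to the tangent space of $\cG_0W$. The map $\cG_0\times_HU\to\mathbb P$ is \'etale on an invariant neighbourhood of the origin. There the preimage of $O$ is a finite union of orbits, and is dense in the preimage of $\overline O$. So, near $0$, the set $\overline O\cap U$ is covered by finitely many closures of $H$-orbits, each containing $0$. An orbit closure in $U$ contains only one closed orbit. Hence each point of $\overline O\cap U$ near $0$ has $0$ in the closure of its own orbit, which proves the claim.

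Let $(W_j,S_j)\to(W,S_\infty)$ in $\cM$. After moving by elements of $\cK$ tending to $1$, we may assume that these points lie in $\cM_0$. Orbits in the boundary of an orbit have smaller dimension. So Lemma~\ref{orbit}, the claim and the minimality of $\dim H$ give $W_j=g_jW$ with $g_j\in\cG_0$, for large $j$. Orbits are embedded submanifolds, so we can take $g_j\to1$. The links $g_j^{-1}S_j$ converge to $S_\infty$, and so their potentials converge uniformly to $\psi$. By Lemma~\ref{local}, for large $j$ some element of $\cG_0$ carries $(W,S_\infty)$ to $(W_j,S_j)$. It preserves the $L^2$ norms, so it lies in $\cK$.

Thus a $\cK$-orbit is open and closed in $\cM$, and is all of $\cM$. All limits, for all $\sigma$, are isomorphic. With \S5 and \S6, this proves the convergence as $t\to\infty$ and parts {\it(i)--(iii)}. Part {\it(iv)} follows because the two initial potentials were arbitrary.
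\end{proof}

\section{The Proof of Theorem~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main2}]
{\it(a)}$\Rightarrow${\it(c)}. Suppose that $\dim\aut(W)>\dim\aut(X)$, and let $h^0=\dim H^0(\E^{1,0})$. The only elements of $\aut(W)$ with zero transverse part are the multiples of $\xi^{1,0}$. By Lemma~\ref{bounded} we obtain $h^0+1$ independent, bounded, holomorphic sections of $\E^{1,0}$ over $S^\circ$. Given a sequence $t_i\to\infty$ as in \S5, multiply them by $\chi_s$, transplant them to $S_i$, and take their $(1,0)$ parts. They remain foliate, by equivariance. If $s\to0$ slowly, we get $(h^0+1)$-dimensional spaces of sections on which $\|\dbar V\|^2/\|V\|^2\to0$. By the min-max principle $\lambda_{t_i}\to0$. Thus $\lambda_t\to0$ for every initial metric.

{\it(c)}$\Rightarrow${\it(d)}. The point $W$ lies in the closure of the $\cG$-orbit of $G(X)$, and points in the boundary of this orbit have stabilizers of larger dimension.

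{\it(d)}$\Rightarrow${\it(f)}. By \S8 we can choose embeddings $G_t$ whose images and links converge to $(W,S_\infty)$. Both $X$ and $W$ are embedded by bases of the functions of degree in $(0,D]$, so $W$ lies in the orbit of $G_t(X)$. Hence there are $g_t\to1$ in $\cG$ with $g_tG_t(X)=W$. Now $\Sigma$ is empty, so by Lemma~\ref{smooth} the push-forwards of $\psi(t)$ by $g_tG_t$ converge smoothly to the soliton.

{\it(f)}$\Rightarrow${\it(b)}. Automorphisms do not change $\lambda_t$. The operator $\dbar$ on $\E^{1,0}$ and its kernel are fixed, so uniformly equivalent transverse metrics have comparable lowest positive eigenvalues.

The implications {\it(b)}$\Rightarrow${\it(a)} and {\it(f)}$\Rightarrow${\it(e)} are immediate. Finally, the flow starting at a soliton moves by automorphisms, so its limit cone is $X$. By Theorem~\ref{main} {\it(iv)}, this proves {\it(e)}$\Rightarrow${\it(d)}.
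\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If a Sasaki-Einstein metric exists, then (F) holds, and so does (T) by Theorem~\ref{main2}. If (F) holds and $\lambda_t\not\to0$, then (T) holds by the same theorem. By \cite[Theorem 1.2]{Col}, (F) and (T) imply exponential convergence to a Sasaki-Einstein metric.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bam} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem{CCHLW} D.-C. Chang, S.-C. Chang, Y. Han, C. Lin and C.-T. Wu, \emph{Gradient shrinking Sasaki-Ricci solitons on Sasakian manifolds of dimension up to seven}, arXiv:2210.12702.
\bibitem{CHLW} S.-C. Chang, Y. Han, C. Lin and C.-T. Wu, \emph{On the Hamilton-Tian conjecture in a compact transverse Fano Sasakian $5$-manifold}, arXiv:2605.20852.
\bibitem{CSW} X. Chen, S. Sun and B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
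\bibitem{CW} X. Chen and B. Wang, \emph{Space of Ricci flows (II)}, arXiv:1405.6797.
\bibitem{Col1} T. Collins, \emph{The transverse entropy functional and the Sasaki-Ricci flow}, arXiv:1103.5720.
\bibitem{Col} T. Collins, \emph{Stability and convergence of the Sasaki-Ricci flow}, arXiv:1105.3947.
\bibitem{CJ} T. Collins and A. Jacob, \emph{On the convergence of the Sasaki-Ricci flow}, arXiv:1110.3765.
\bibitem{CS} T. Collins and G. Sz\'ekelyhidi, \emph{Sasaki-Einstein metrics and K-stability}, Geom. Topol. 23 (2019).
\bibitem{Dav} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem{DSz} R. Dervan and G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem{DS1} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
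\bibitem{DS2} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).
\bibitem{ElK} A. El Kacimi-Alaoui, \emph{Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications}, Compositio Math. 73 (1990).
\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{GZ} P. Guan and X. Zhang, \emph{Regularity of the geodesic equation in the space of Sasakian metrics}, Adv. Math. 230 (2012).
\bibitem{HS} M. Haiman and B. Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. 13 (2004).
\bibitem{HanLi} J. Han and C. Li, \emph{Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem{He} W. He, \emph{The Sasaki-Ricci flow and compact Sasakian manifolds of positive transverse holomorphic bisectional curvature}, arXiv:1103.5807.
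\bibitem{HeLi} W. He and J. Li, \emph{Geometrical pluripotential theory on Sasaki manifolds}, arXiv:1803.00687.
\bibitem{His} T. Hisamoto, \emph{Geometric flow, multiplier ideal sheaves and optimal destabilizer for a Fano manifold}, J. Geom. Anal. 33 (2023).
\bibitem{LZ} Y. Li and J. Zhang, \emph{Scalar curvature bounds and tangent cones for K\"ahler-Ricci shrinkers}, arXiv:2610.05643.
\bibitem{MSY} D. Martelli, J. Sparks and S.-T. Yau, \emph{Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008).
\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).
\bibitem{PSSW} D. H. Phong, J. Song, J. Sturm and B. Weinkove, \emph{The K\"ahler-Ricci flow and the $\dbar$ operator on vector fields}, arXiv:0705.4048.
\bibitem{PS} D. H. Phong and J. Sturm, \emph{On stability and the convergence of the K\"ahler-Ricci flow}, arXiv:math/0412185.
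\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge University Press, 2002.
\bibitem{SW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, arXiv:1107.1853.
\bibitem{SWZ} K. Smoczyk, G. Wang and Y. Zhang, \emph{The Sasaki-Ricci flow}, Internat. J. Math. 21 (2010).
\bibitem{TZ} G. Tian and Z. Zhang, \emph{Regularity of K\"ahler-Ricci flows on Fano manifolds}, Acta Math. 216 (2016).
\bibitem{WZ1} F. Wang and X. Zhu, \emph{Tian's partial $C^0$-estimate implies Hamilton-Tian's conjecture}, arXiv:2002.05501.
\bibitem{WZ2} F. Wang and X. Zhu, \emph{Uniformly strong convergence of K\"ahler-Ricci flows on a Fano manifold}, arXiv:2009.10354.
\bibitem{WaZh} G. Wang and Y. Zhang, \emph{The Sasaki-Ricci flow on Sasakian 3-spheres}, arXiv:1303.2491.
\bibitem{Zh} Z. Zhang, \emph{K\"ahler Ricci flow with vanished Futaki invariant}, arXiv:1011.4799.
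\end{thebibliography}
\end{document}
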